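# Explicit Codes and Capacity Bounds for Many Traces of the Binary Deletion Channel and the Poisson Repeat Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** The binary deletion channel with parameter $p$ has capacity $\Theta(1-p)$. We study its capacity $C_t(p)$ when the receiver sees $t$ independent outputs, called traces. For erasures, $t$ outputs multiply the capacity by about $t$, until it becomes a constant. We prove that for deletions the factor is $2^{\Theta(\sqrt{\log t})}$, uniformly in $p$, and we achieve it with explicit codes that are encoded and decoded in polynomial time. In particular, as $p\to1$, the number of traces needed for any fixed rate in $(0,1)$ is $2^{\Theta(\log^2(1/(1-p)))}$. The same bounds hold for the Poisson repeat channel.

Our inner code rests on a new combinatorial fact: almost every binary word of length $n$ is determined by the multiset of its subsequences of length $(4+o(1))\log n$. We also show that reconstructing a uniformly random word requires $n^{\Theta(\log n)}$ traces when $1-p=n^{-\alpha}$, for every fixed $\alpha\in(0,1]$.

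## 1 Introduction

This paper asks how much a receiver gains from seeing several independent outputs of a channel that deletes most of its input.

The binary deletion channel, BDC$_p$, removes each input bit independently with probability $p$ and closes the gaps. Its output is called a *trace*. For instance, $0110$ and $101$ are both possible traces of $010110$. In the $t$-trace channel, the receiver gets $t$ independent traces of a single word. A main motivation is DNA storage, where sequencing returns many noisy reads of each stored strand [CGMR20]. We also consider the Poisson repeat channel, which replaces each bit by a Poisson number of copies.

A code with $2^{Rn}$ words of length $n$ has *rate* $R$. The *capacity* $C_t(p)$ is the supremum of the rates at which a codeword can be recovered from $t$ traces with error probability tending to zero. Here $t$ and $p$ are fixed and $n$ grows.

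It is helpful to compare with erasures, where the receiver is told which bits were lost. There the capacity with $t$ outputs is $1-p^t=\Theta(\min\{1,t(1-p)\})$, so about $1/(1-p)$ outputs give constant rate. For $t=1$, deletions are worse than erasures by only a constant factor, even as $p\to1$ [MD06].

Does this remain true for many traces? If not, how many traces does constant rate require? We answer the first question negatively, and the second up to a constant factor in the exponent.

### 1.1 Previous Work

**One trace.** Mitzenmacher and Drinea [MD06] proved that $C_1(p)\ge(1-p)/9$. Guruswami and Li [GL19] gave explicit codes of rate $(1-p)/120$, and Con and Shpilka [CS19] reached $(1-p)/16$. Efficient codes approaching $C_1(p)$ are now known [PLW22, Rub22]. For recent numerical bounds see [AD26, Pap26, PR26].

**Coding for many traces.** Haeupler and Mitzenmacher [HM14] studied the $t$-trace channel for $p\to0$. Its capacity is discussed in the survey [CR21], and Con and Ribeiro [CoR25] prove general coding theorems for multi-trace channels without determining the capacity. Cheraghchi, Gabrys, Milenkovic and Ribeiro [CGMR20] introduced coded trace reconstruction.

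The work closest to ours is by Brakensiek, Li and Spang [BLS20]. For fixed $p$, they obtain rate $1-\eta$ with $\exp(O_p(\log^{1/3}(1/\eta)))$ traces, using the algorithm of [HPPZ20] for random words. Their concern is the dependence on $\eta$, and ours is the dependence on $p$.

**Trace reconstruction.** The uncoded problem goes back to [BKKM04]. For fixed $p$, the worst-case upper bound $\exp(O(n^{1/3}))$ [DOS17, NP17] has recently been improved to a quasipolynomial one [BVW26], which extends to $1-p\ge1/\mathrm{polylog}(n)$. A lower bound of $n^{\Omega(\log\log n)}$ appears in [OAI26].

To the best of our knowledge, earlier results place the number of traces needed for constant rate only between $\Omega(1/(1-p))$ and an exponential in a power of $1/(1-p)$.

**Decks.** The *$k$-deck* of a word is the multiset of its subsequences of length $k$. Every word of length $n$ is determined by its $O(\sqrt n)$-deck [KR97]. Some pairs of distinct words share their $k$-deck for $k=\exp(\Omega(\sqrt{\log n}))$ [DS03]. We are not aware of an earlier logarithmic bound for typical words.

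### 1.2 Our Results

All logarithms are to base 2. Our main result is a code construction.

**Theorem 1.1.** *For every $\eta\in(0,1)$ there is a $t_0$ such that, for every $t\ge t_0$ and every $p\in(0,1)$, there are binary codes of arbitrarily large length $n$ with the following properties.*

1. *The rate is at least $(1-\eta)/N$, where $N=\big\lceil 2^{-\frac13\sqrt{\log t}}/(1-p)\big\rceil$.*
2. *Every message is recovered from $t$ traces of the BDC$_p$ with probability $1-\exp(-\Omega(n))$.*
3. *Construction, encoding and decoding take time polynomial in $n$.*

The constants in items 2 and 3 may depend on $\eta$, $p$ and $t$. The threshold $t_0$ does not depend on $p$. The next theorem shows that the square root in the exponent is correct.

**Theorem 1.2.** *For every $t\ge2$ and $p\in(0,1)$,*
$$C_t(p)\le 40\,(1-p)\,2^{2\sqrt{\log t}}\log(t+1).$$

**Corollary 1.3.** *There is an absolute constant $c>0$ such that, for all $t\ge2$ and $p\in(0,1)$,*
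$$c\cdot\min\Big\{1,\,(1-p)2^{\frac13\sqrt{\log t}}\Big\}\le C_t(p)\le\min\Big\{1,\,(1-p)2^{(2+o(1))\sqrt{\log t}}\Big\},$$
*where the $o(1)$ depends only on $t$. For fixed $R\in(0,1)$ and $p\to1$, the least $t$ with $C_t(p)\ge R$ satisfies*
$$\tfrac14-o(1)\le\frac{\log t}{\log^2\frac1{1-p}}\le9+o(1).$$

The proofs also give two results that involve no coding.

**Theorem 1.4.** *Let $3\le k\le n$. All but a $2n^22^{-k/2}$ fraction of the words in $\{0,1\}^n$ share their $k$-deck with no other word, and can be computed from it in time $\mathrm{poly}(n,2^k)$. If $k\le\log n-2\log\log n-1$, then only an $o(1)$ fraction of the words are determined by their $k$-deck.*

**Theorem 1.5.** *Fix $\alpha\in(0,1]$ and let $1-p=n^{-\alpha}$. A uniformly random word of length $n$ can be recovered with probability $1-o(1)$ from $n^{(8+o(1))\log n}$ traces. Recovering it with probability $1/2$ requires $n^{(\alpha^2/4-o(1))\log n}$ traces.*

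### 1.3 Construction and Proof Overview

We start from the scheme of Con and Shpilka [CS19], which refines that of [GL19]. They take an inner code with short runs, blow it up by a factor proportional to $1/(1-p)$, and separate inner codewords by buffers of zeros. After the blow-up, the analysis depends on the expected number of surviving copies of a symbol, and no longer on $p$.

**Construction.** A codeword is a sequence of *frames*. Each frame has a buffer, a label and a payload. The payload is an inner codeword of length $m=2^{\Theta(\sqrt{\log t})}$ in which every bit is repeated $N$ times. When $p$ is close to 1, a bit of the inner codeword leaves only about $2^{-\frac13\sqrt{\log t}}$ copies in a trace, in expectation. This small blow-up is the source of the gain in rate. The buffer and the label are blown up much more, so that they can be read from each trace separately.

**Decoding.** We cut every trace at its buffers, read the labels by comparing run lengths with a threshold, and use the labels to group the pieces by frame. From the $t$ pieces of a frame we compute exactly how often each word of length $O(\log m)$ occurs as a subsequence of its inner codeword. This needs $m^{O(\log m)}$ traces. Linear algebra then recovers the inner codeword from these counts.

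**Analysis.** The central step is to show that the counts determine most words. We attach a vector of subsequence counts to every prefix and every suffix of a word. For a random word, the prefix vectors are linearly independent, and so are the suffix vectors. When this happens, the short counts determine a weighted automaton that computes all the counts, including the count of the word itself.

For the converse, we divide the input into windows so short that few traces keep $\sqrt{\log t}$ bits of a given window. The $t$ traces of a window then amount to a small histogram.

**Comparison to [CS19] and [BLS20].** The blow-up, the restriction on runs, the buffers and the threshold decoding come from [CS19, GL19]. Labelling the frames by a synchronization string, in order to align many traces, comes from [BLS20]. Recovering a weighted automaton from a Hankel matrix of full rank is classical [CP71, Fli74]. The connection between traces and decks is also well known; see for example [CDLSS23]. Our contributions are the independence of the prefix vectors, the inner code that it yields, and the matching converse.

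### 1.4 Organization

Section 2 collects notation and cited results. Section 3 builds the inner code and proves Theorem 1.4. Sections 4 and 5 describe and analyze the full code. Section 6 proves the converse and Theorem 1.5, and Section 7 treats the Poisson repeat channel.

## 2 Preliminaries

We write $\varepsilon=1-p$. A *run* is a maximal substring of equal symbols. The word $x^{(N)}$ is obtained from $x$ by repeating every bit $N$ times.

**Definition 2.1.** For binary words $x$ and $w$, let $\#_w(x)$ be the number of occurrences of $w$ as a subsequence of $x$. For the empty word, $\#_\emptyset(x)=1$.

Splitting an occurrence between two concatenated words gives
$$\#_w(xy)=\sum_{w=uv}\#_u(x)\,\#_v(y).\tag{1}$$
If $|u|=j\le k\le|x|$, then
$$\sum_{|w|=k}\#_w(x)\,\#_u(w)=\binom{|x|-j}{k-j}\#_u(x).$$
Hence, for a word of known length, the $k$-deck determines all counts $\#_u(x)$ with $|u|\le k$.

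### 2.1 Facts from Probability

**Lemma 2.2** (Chernoff bounds; see [MU05]). *Let $Z$ have mean $\mu$, and be either Poisson or a sum of independent indicators. Then $\Pr[Z\le\mu/2]\le e^{-\mu/8}$. For every $\nu\ge\mu$ we have $\Pr[Z\ge1.9\nu]\le e^{-\nu/4}$.*

**Lemma 2.3.** *Let $Z$ be the number of output symbols produced by $L$ input bits. Then $\mathbb EZ=\varepsilon L$ and $\Pr[Z=0]\le e^{-\varepsilon L}$. For every integer $s\geq 0$,*
$$\Pr[Z=s]\le\mathbb E\binom Zs\le\frac{(\varepsilon L)^s}{s!}.$$

*Proof.* The variable $Z$ is binomial, so $\Pr[Z=0]=(1-\varepsilon)^L$ and $\mathbb E\binom Zs=\binom Ls\varepsilon^s$. ∎

### 2.2 Synchronization Strings and the Outer Code

A string $s_1\cdots s_K$ is *$\gamma$-self-matching* if the following holds. Whenever $i_1<\dots<i_q$ and $j_1<\dots<j_q$ satisfy $i_a\ne j_a$ and $s_{i_a}=s_{j_a}$ for all $a$, we have $q\le\gamma K$. The synchronization strings of Haeupler and Shahrasbi have this property.

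**Theorem 2.4** ([HS17, HS18]). *For every fixed $\gamma\in(0,1/2)$, a $\gamma$-self-matching string of length $K$ over an alphabet of size $\gamma^{-O(1)}$ can be constructed deterministically in time $\mathrm{poly}(K)$.*

As the outer code we use a standard concatenated code.

**Theorem 2.5** (see [For66]). *For every $\eta\in(0,1)$ there is a $\delta>0$ such that, for every large enough length, there is a binary code of rate at least $1-\eta/2$ that corrects a $\delta$ fraction of bit flips. It can be constructed, encoded and decoded in polynomial time.*

## 3 The Inner Code

Fix $\ell\ge1$. Let $\mathcal A$ be the rational vector space with basis $\{e_w: w\in\{0,1\}^*,\ |w|\le\ell\}$. We make it an associative algebra by setting $e_ue_v=e_{uv}$ if $|uv|\le\ell$, and $e_ue_v=0$ otherwise. Define
$$\Phi(x)=\sum_{|w|\le\ell}\#_w(x)\,e_w.$$
This is the truncated Magnus expansion [Lot83, Chapter 6]. By (1), $\Phi(xy)=\Phi(x)\Phi(y)$. Every $\Phi(x)$ is invertible, since it is the identity $e_\emptyset$ plus a nilpotent element.

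**Definition 3.1.** A word $x\in\{0,1\}^m$ is *$\ell$-independent* if the images under $\Phi$ of its $m+1$ prefixes are linearly independent, and the same holds for its $m+1$ suffixes. The empty word and $x$ itself count both as prefixes and as suffixes.

We need two propositions. The first says that independence is typical once $\ell$ is somewhat larger than $2\log m$.

**Proposition 3.2.** *A uniformly random $x\in\{0,1\}^m$ is $\ell$-independent with probability at least $1-m^22^{-\ell}$.*

*Proof.* Write $\Phi_i=\Phi(x_1\cdots x_i)$. We bound the probability that $\Phi_i$ lies in the span of $\Phi_0,\dots,\Phi_{i-1}$.

For $i\le\ell$ this is impossible. The coefficient of $e_{x_1\cdots x_i}$ is 1 in $\Phi_i$ and 0 in all the earlier vectors.

Let $i>\ell$. Write $x_1\cdots x_i=gz$ with $|z|=\ell$, and condition on $g$. Let $\pi$ be the coordinate projection onto the span of $\{e_w:|w|=\ell\}$. Consider the linear map
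$$T(f)=\pi\big(\Phi(g)^{-1}f\big),$$
which depends only on $g$. It acts on the prefix vectors as follows.

* $T(\Phi_i)=\pi(\Phi(z))=e_z$.
* If $i-\ell\le j<i$, then $T(\Phi_j)=\pi(\Phi(z'))$ for a proper prefix $z'$ of $z$. This is 0, because $|z'|<\ell$.
* If $0\le j<i-\ell$, then $T(\Phi_j)$ depends only on $g$.

So if $\Phi_i$ lies in the span of its predecessors, then $e_z$ lies in a subspace of dimension at most $i-\ell$ that is determined by $g$. Such a subspace contains at most $i-\ell$ basis vectors. Since $z$ is uniform and independent of $g$, this has probability at most $(i-\ell)2^{-\ell}$.

Summing over $i$, the prefix vectors are dependent with probability at most $\frac12m^22^{-\ell}$. Reversing both $x$ and $w$ preserves $\#_w(x)$, so the same bound holds for the suffix vectors. ∎

The second proposition says that an independent word can be read off from its short subsequences.

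**Proposition 3.3.** *Let $x\in\{0,1\}^m$ be $\ell$-independent. No other word of length $m$ has the same counts $\#_w(x)$ for all $|w|\le2\ell+1$. Moreover, $x$ can be computed from these counts in time $\mathrm{poly}(m,2^\ell)$.*

*Proof.* For $a\in\{0,1\}$, let $M_a$ be the matrix indexed by $\{0,\dots,m\}$ whose $(i,j)$ entry is 1 if $i<j$ and $x_j=a$, and is 0 otherwise. Put $M_w=M_{w_1}\cdots M_{w_{|w|}}$. Let $\mathbf e$ be the row vector $(1,0,\dots,0)$ and let $\mathbf 1$ be the all-ones column vector. Then
$$\#_w(x)=\mathbf eM_w\mathbf 1\qquad\text{for every word }w.$$

Let $P$ be the matrix with rows $\mathbf eM_u$ for $|u|\le\ell$, and let $Q$ be the matrix with columns $M_v\mathbf 1$ for $|v|\le\ell$.

The $j$th entry of $\mathbf eM_u$ counts the occurrences of $u$ that end at position $j$. In the notation of the previous proof, the columns of $P$ are therefore $\Phi_0,\Phi_1-\Phi_0,\dots,\Phi_m-\Phi_{m-1}$. The $i$th entry of $M_v\mathbf 1$ is $\#_v(x_{i+1}\cdots x_m)$, so the rows of $Q$ are the suffix vectors. By independence, $P$ has full column rank and $Q$ has full row rank.

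The matrices
$$H=PQ=\big(\#_{uv}(x)\big)_{u,v}\qquad\text{and}\qquad H_a=PM_aQ=\big(\#_{uav}(x)\big)_{u,v}$$
consist of given counts, and $H$ has rank $m+1$. Choose $m+1$ rows and $m+1$ columns that form an invertible submatrix $H'$. Let $H_a'$, $P'$ and $Q'$ be the corresponding restrictions. Since $H'=P'Q'$, the square matrices $P'$ and $Q'$ are invertible.

With $u$ ranging over the chosen rows and $v$ over the chosen columns, we can compute
$$B_a:=H'^{-1}H'_a=Q'^{-1}M_aQ',\qquad \mathbf y:=\big(\#_v(x)\big)_v=\mathbf eQ',\qquad \mathbf z:=H'^{-1}\big(\#_u(x)\big)_u=Q'^{-1}\mathbf 1.$$
Writing $B_w=B_{w_1}\cdots B_{w_{|w|}}$, we obtain
$$\#_w(x)=\mathbf yB_w\mathbf z\qquad\text{for words $w$ of every length.}\tag{2}$$

Suppose that $x'\in\{0,1\}^m$ has the same counts up to length $2\ell+1$. It gives the same $H'$, $B_a$, $\mathbf y$ and $\mathbf z$. The derivation of (2) used only that $H'$ is invertible, so it applies to $x'$ as well. Taking $w=x$ gives $\#_x(x')=1$, and hence $x'=x$.

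Finally, by (2), the number $\mathbf yB_u(B_0+B_1)^{m-|u|}\mathbf z$ is 1 if $u$ is a prefix of $x$ and is 0 otherwise. This recovers $x$ one bit at a time. All the steps are rational linear algebra of the stated complexity. ∎

*Proof of Theorem 1.4.* For the first statement, apply the two propositions with $m=n$ and $\ell=\lfloor(k-1)/2\rfloor\ge k/2-1$.

For the second, a $k$-deck consists of $2^k$ integers between $0$ and $\binom nk$. There are therefore at most $(n+1)^{k2^k}$ decks. For the stated $k$ and large $n$, this is at most $2^{0.6n}$. ∎

An inner codeword must also be easy to tell apart from a buffer, so we exclude long runs of zeros.

**Proposition 3.4.** *Let $m=2^h$. There is a set $C_{\rm in}\subseteq\{0,1\}^m$ of size $2^{m-1}$ whose words are $(2h+2)$-independent and do not contain $h+2$ consecutive zeros.*

*Proof.* A random word fails the first condition with probability at most $1/4$, by Proposition 3.2. It fails the second with probability at most $m2^{-h-2}=1/4$. ∎

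## 4 Construction

Fix $\eta$, $p$ and $t$. In this section and the next, "for large $t$" means for all $t$ above a threshold that depends only on $\eta$.

**The parameters.** For the inner code, set
$$h=\big\lfloor0.35\sqrt{\log t}\big\rfloor,\qquad m=2^h,\qquad\ell=2h+2,\qquad k=2\ell+1,\qquad r=h+2.$$
Since $8\cdot0.35^2<1$, for large $t$ we have
$$(8m^2)^{k+1}=2^{(2h+3)(4h+6)}\le t\le2^{9h^2}.\tag{3}$$

For the blow-up, set
$$\lambda_0=2^{-\frac13\sqrt{\log t}},\qquad N=\lceil\lambda_0/\varepsilon\rceil,\qquad\lambda=\varepsilon N.$$
If $N=1$ then $\lambda=\varepsilon$. Otherwise $\varepsilon<\lambda_0$, and so $\lambda<2\lambda_0$. In both cases $\lambda\ge\lambda_0$. Thus, for large $t$,
$$\lambda\le1\qquad\text{and}\qquad\lambda m\ge2^{\frac1{60}\sqrt{\log t}-1}\ge h^8.\tag{4}$$

For the buffers and labels, set
$$G=h^3,\qquad D=rG,\qquad U=\lceil D/\varepsilon\rceil,\qquad\gamma=\frac1{mt}.$$

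The number of frames $K$ is the parameter that tends to infinity. Let $s_1\cdots s_K$ be the string of Theorem 2.4. We write its symbols as binary words of length $b=O(\log(1/\gamma))=O(h^2)$.

**Encoding.** Encode the message with the code of Theorem 2.5 of length $K(m-1)$. Divide the result into $K$ parts of $m-1$ bits, and map them to words $x_1,\dots,x_K\in C_{\rm in}$ by a fixed bijection.

A label is written with short and long runs of ones. For $\sigma\in\{0,1\}^b$, let
$$\mathrm{Lab}(\sigma)=1^{(1+3\sigma_1)U}\,0^U\cdots1^{(1+3\sigma_b)U}\,0^U.$$
The codeword is $F_1\cdots F_K$, where
$$F_i=\underbrace{0^{16U}}_{\text{buffer}}\ \underbrace{\mathrm{Lab}(s_i)}_{\text{label}}\ \underbrace{1^U}_{\text{guard}}\ \underbrace{x_i^{(N)}}_{\text{payload}}\ \underbrace{1^U}_{\text{guard}}.$$
We call the buffer, the $2b$ runs of the label and the two guards the *control segments* of the frame. They do not depend on the message.

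**Block length and rate.** The control segments of a frame have total length at most $(18+5b)U=O(h^6/\varepsilon)$. By (4), the payload has length $Nm=\lambda m/\varepsilon\ge h^8/\varepsilon$. Hence the block length is $n=KNm(1+O(h^{-2}))$. For large $t$, the rate is at least
$$\frac{(1-\eta/2)(m-1)}{Nm\,(1+O(h^{-2}))}\ge\frac{1-\eta}N.\tag{5}$$

**Run time analysis.** The inner code is found by exhaustive search, in time independent of $K$. The other steps take time polynomial in $K$.

## 5 Correctness and Analysis

The decoder works as follows.

> **Algorithm 1.** *Input:* $t$ traces of a codeword.
>
> 1. **Finding buffers.** Cut each trace just before every run of more than $8D$ zeros. Discard what precedes the first cut, and call the other parts *pieces*.
> 2. **Reading labels.** The $j$th bit of the label of a piece is 1 if its $j$th run of ones is longer than $2D$, and is 0 otherwise. A piece with fewer than $b$ runs of ones gets the label $\bot$.
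> 3. **Aligning.** For each trace, find a longest common subsequence of its sequence of labels and $s_1\cdots s_K$. A piece that is matched to position $i$ is *assigned* to frame $i$.
> 4. **Inner decoding.** For each frame, run the procedure of Proposition 5.5 on the pieces assigned to it. If there are fewer than $t$ pieces, or no word of $C_{\rm in}$ is returned, use an arbitrary word of $C_{\rm in}$.
> 5. **Outer decoding.** Convert the $K$ words to $K(m-1)$ bits and apply the outer decoder.

**Run time analysis of Algorithm 1.** The alignments and the subsequence counts are computed by dynamic programming. For fixed $p$ and $t$, every step takes time polynomial in $n$.

### 5.1 Correctness of the Decoding Algorithm

**Proposition 5.1.** *For large $t$, Algorithm 1 returns the transmitted message with probability at least $1-2e^{-K/(4m^2)}$.*

Four things can go wrong:

1. A control segment leaves too few or too many symbols.
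2. A payload leaves a run of zeros that looks like a buffer.
3. A frame is not assigned its own trace.
4. The inner decoder fails although it is given the right pieces.

We treat these in turn, and prove Proposition 5.1 afterwards.

#### 5.1.1 Damaged Buffers and Labels

A control segment has length $cU$ with $c\in\{1,4,16\}$. It is *damaged* in a trace if the number of symbols it leaves lies outside the open interval $(cD/2,2cD)$.

**Proposition 5.2.** *A control segment is damaged with probability at most $2e^{-D/8}$.*

*Proof.* The expected number of symbols is between $cD$ and $c(D+1)$. For large $t$ we have $2D\ge1.9(D+1)$. Now apply both parts of Lemma 2.2. ∎

#### 5.1.2 Spurious Buffers

**Proposition 5.3.** *Let $x\in C_{\rm in}$. A trace of $x^{(N)}$ contains $4D$ consecutive zeros with probability at most $2me^{-G/4}$.*

*Proof.* Divide $x$ into consecutive groups of $r\lceil G/\lambda\rceil$ bits, where the last group may be incomplete. There are at most $m$ groups.

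Every $r$ consecutive bits of $x$ include a one. After the blow-up, a complete group therefore contains at least $NG/\lambda=G/\varepsilon$ ones. By Lemma 2.3, it leaves no one in the trace with probability at most $e^{-G}$.

Since $\lambda\le1$, each group leaves at most $r(G+1)$ symbols in expectation. By Lemma 2.2, it leaves at least $2rG=2D$ symbols with probability at most $e^{-G/4}$.

Suppose that none of these events occurs. Then the first and last symbols of a run of zeros come from the same group or from adjacent groups, because a group strictly between them would be complete and would leave a one. So the run is shorter than $4D$. ∎

Call a frame *clean* in a trace if none of its control segments is damaged and its payload does not leave $4D$ consecutive zeros. By the last two propositions and (3), for large $t$,
$$\Pr[\text{a given frame is not clean in a given trace}]\le e^{-\Omega(h^3)}\le\frac1{m^2t}.\tag{6}$$

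#### 5.1.3 Wrong Alignment

**Proposition 5.4.** *Consider a trace in which $q$ frames are not clean. For all but at most $9mq+\gamma K$ indices $i$, the piece assigned to frame $i$ is exactly the part of the trace produced by $F_i$.*

*Proof.* Call a frame *intact* if it and its neighbors are clean. Let $z\le3q$ be the number of frames that are not intact.

The output of a clean frame begins with more than $8D$ zeros and ends with a one. All its other runs of zeros are shorter than $4D$, since the guards separate the payload from the other zeros. It follows that the output of an intact frame is exactly one piece. We call such a piece *genuine*. Its label is read correctly, because short runs of the label leave fewer than $2D$ symbols, long runs leave more than $2D$, and no run of the label vanishes.

Every other piece begins inside the output of a frame that is not intact. A frame has at most $1+b+m\le2m$ runs of zeros, and the channel cannot increase this number. So at most $2mz$ pieces are not genuine.

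The genuine pieces show that the common subsequence found in Step 3 has at least $K-z$ matched pairs. At most $2mz$ of them use a piece that is not genuine. Consider the pairs that match the genuine piece of a frame $i$ to a position $j\ne i$. They satisfy $s_i=s_j$ and are increasing in both $i$ and $j$, so there are at most $\gamma K$ of them. All the remaining pairs are correct. The number of exceptional indices is thus at most $z+2mz+\gamma K\le9mq+\gamma K$. ∎

#### 5.1.4 Wrong Inner Decoding

The decoder cannot tell where a guard ends and the payload begins. It therefore works with traces of the whole frame, and subtracts the contribution of the known control segments. We state the result for general parameters, because Section 6 uses it again.

**Proposition 5.5.** *Let $x\in\{0,1\}^m$ be $\ell$-independent, and let $k=2\ell+1$. Let $\lambda=\varepsilon N$ satisfy $\lambda m\ge1$, and let $A,A'$ be known words of total length at most $Nm$. There is a procedure that, given $t\ge(8m^2)^{k+1}$ independent traces of $A\,x^{(N)}A'$, returns $x$ with probability at least $1-21/m^2$.*

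*Proof.* Let $Y$ be one trace, and let $w$ be a word of length $j$, with $1\le j\le k$. We first show that
$$\mathbb E\big[\lambda^{-j}\#_w(Y)\big]=\#_w(x)+\sum_{|u|<j}a_{w,u}\,\#_u(x),\tag{7}$$
where the coefficients $a_{w,u}$ are known and do not depend on $x$.

Write $Y=Y_AY_xY_{A'}$ according to the origin of the symbols. Let $Z$ be the number of symbols produced by $N$ input bits, so that $\mathbb EZ=\lambda$. An occurrence of a word $v$ in $Y_x$ uses $c_1,\dots,c_s\ge1$ copies of the bits in some positions $i_1<\dots<i_s$ of $x$. If these positions spell $u$, then $v=u_1^{c_1}\cdots u_s^{c_s}$. Hence
$$\mathbb E\,\#_v(Y_x)=\sum_u\#_u(x)\sum_{\substack{c_1,\dots,c_{|u|}\ge1\\ u_1^{c_1}\cdots u_{|u|}^{c_{|u|}}=v}}\ \prod_{i=1}^{|u|}\mathbb E\binom Z{c_i}.$$
The term $u=v$ equals $\lambda^{|v|}\#_v(x)$, and every other nonzero term has $|u|<|v|$.

By (1) and the independence of the three parts of $Y$,
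$$\mathbb E\,\#_w(Y)=\sum_{w=v'vv''}\mathbb E\,\#_{v'}(Y_A)\cdot\mathbb E\,\#_v(Y_x)\cdot\mathbb E\,\#_{v''}(Y_{A'}).$$
Only the term $v=w$ involves a count of length $j$ in $x$. This proves (7).

Next we bound the variance. We have $\#_w(Y)\le\binom{|Y|}j$. A set of size $s$ is the union of an ordered pair of subsets in at most $3^s$ ways. The input has at most $2Nm$ bits and $2\lambda m\ge1$, so Lemma 2.3 gives
$$\mathbb E\big[\#_w(Y)^2\big]\le\sum_{s=j}^{2j}3^s\,\mathbb E\binom{|Y|}s\le\sum_{s=j}^{2j}\frac{3^s(2\lambda m)^s}{s!}\le e^3(2\lambda m)^{2j}.$$
Thus $\lambda^{-j}\#_w(Y)$ has variance at most $21(2m)^{2k}$. Note that this bound involves neither $p$ nor $N$.

The procedure averages $\lambda^{-|w|}\#_w(Y)$ over the $t$ traces, for each of the fewer than $2^{k+1}$ words $w$. By Chebyshev's inequality, all the averages are at distance less than $1/2$ from their means, except with probability at most
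$$2^{k+1}\cdot\frac{84\,(2m)^{2k}}t=\frac{168\,(8m^2)^k}t\le\frac{21}{m^2}.$$

In that case the counts of $x$ are recovered exactly, in order of increasing length. Once the shorter counts are known, we subtract the sum in (7) from the average and round to the nearest integer. Proposition 3.3 then yields $x$. ∎

We can now combine the four estimates.

*Proof of Proposition 5.1.* The outputs of different frames and different traces are independent. By (6) and Lemma 2.2, the total number of unclean frames over all $t$ traces is at most $2K/m^2$, except with probability $e^{-K/(4m^2)}$. In that case, summing Proposition 5.4 over the traces shows that all but at most
$$9m\cdot\frac{2K}{m^2}+t\gamma K=\frac{19K}m$$
frames are assigned exactly their own $t$ traces.

Call a frame *unlucky* if the procedure of Proposition 5.5 fails on its true $t$ traces. This event does not refer to the alignment. The hypotheses of that proposition hold by (3), (4) and the length estimate in Section 4. So the frames are unlucky independently, each with probability at most $21/m^2$. By Lemma 2.2, at most $K/m$ frames are unlucky, except with probability $e^{-K/(4m^2)}$.

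If both bounds hold, at most $20K/m$ inner codewords are wrong. The outer decoder then sees at most a $20/m$ fraction of flipped bits. For large $t$ this is below the constant $\delta$ of Theorem 2.5, and the message is recovered. ∎

### 5.2 Proof of Theorem 1.1

Every requirement that $t$ be large was independent of $p$ and $K$. Let $t_0$ satisfy all of them. The rate is given by (5). The error probability is given by Proposition 5.1, since $K=\Theta(n)$ for fixed $p$ and $t$. The running times were bounded in Section 4 and after Algorithm 1. ∎

## 6 An Upper Bound on the Rate

We bound the information that $t$ traces carry, for an arbitrary input distribution.

**Proposition 6.1.** *Let $X$ be a random word in $\{0,1\}^n$, and let $Y_1,\dots,Y_t$ be traces of $X$ that are independent given $X$, with $t\ge2$. Then*
$$I(X;Y_1,\dots,Y_t)\le40\,(\varepsilon n+1)\,2^{2\sqrt{\log t}}\log(t+1).$$

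*Proof.* Let $a=\lceil\sqrt{\log t}\rceil$. If $\varepsilon>2^{-a}$, then the right side exceeds $n$ and there is nothing to prove.

Otherwise let $L=\lfloor2^{-a}/\varepsilon\rfloor$, so that $2^{-a-1}\le\varepsilon L\le2^{-a}$. Divide the input into windows of length $L$, the last of which may be shorter. There are at most $2^{a+1}(\varepsilon n+1)$ windows. Let $S_i$ be the multiset of the $t$ words that window $i$ contributes to the traces.

Given $X$, the windows are independent, and the $t$ words of each window are independent and identically distributed. We can therefore generate the traces from the multisets alone: order each multiset uniformly at random, independently of the others, and concatenate. By the data processing inequality,
$$I(X;Y_1,\dots,Y_t)\le\sum_iH(S_i).$$

To describe $S_i$, first give the multiplicities of the words shorter than $a$. These have entropy at most $2^a\log(t+1)$.

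Then list the remaining words, with repetitions, in a prefix-free form. It suffices to use $2j+2$ bits for a word of length $j$, and one more bit to end the list. For $j\ge a$ we have $(\varepsilon L)^j\le2^{-a^2}\le1/t$. By Lemma 2.3, the expected length of the list is at most
$$1+t\sum_{j\ge a}(2j+2)\frac{(\varepsilon L)^j}{j!}\le1+\sum_{j\ge1}\frac{2j+2}{j!}<10.$$

Hence $H(S_i)\le2^a\log(t+1)+10\le5\cdot2^a\log(t+1)$. Multiplying by the number of windows and using $4^a\le4\cdot2^{2\sqrt{\log t}}$ completes the proof. ∎

*Proof of Theorem 1.2.* Let $X$ be a uniformly random word of a code with rate $R$ and vanishing error probability. Fano's inequality gives $I(X;Y_1,\dots,Y_t)\ge(R-o(1))n$. Apply Proposition 6.1 and let $n\to\infty$. ∎

*Proof of Corollary 1.3.* The upper bound on $C_t(p)$ follows from Theorem 1.2 and $C_t(p)\le1$. For the lower bound, apply Theorem 1.1 with $\eta=1/2$ and use $\lceil y\rceil\le2\max\{1,y\}$. The finitely many values $t<t_0$ are covered by $C_t(p)\ge C_1(p)\ge(1-p)/16$ [CS19].

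For the second statement, take $t=\lceil2^{9\log^2(1/\varepsilon)}\rceil$. Then $N=1$, so Theorem 1.1 with $\eta=1-R$ gives rate $R$ once $p$ is close enough to 1. Conversely, if $C_t(p)\ge R$, then Theorem 1.2 gives $(2+o(1))\sqrt{\log t}\ge\log(1/\varepsilon)$. ∎

*Proof of Theorem 1.5.* Let $\ell=\lceil2\log n+\log\log n\rceil$. By Proposition 3.2, a random word is $\ell$-independent with probability at least $1-1/\log n$. Apply Proposition 5.5 with $m=n$, $N=1$ and empty words $A,A'$. This is allowed because $\varepsilon n\ge1$. The number of traces is $(8n^2)^{2\ell+2}=n^{(8+o(1))\log n}$.

Conversely, success probability $1/2$ implies $I(X;Y_1,\dots,Y_t)\ge n/2-1$, by Fano's inequality. Proposition 6.1 then gives
$$2\sqrt{\log t}+\log\log(t+1)\ge\alpha\log n-O(1),$$
which is the claimed bound. ∎

**Remark 6.2.** No worst-case reconstruction theorem can give the upper bound in Theorem 1.5. By [DS03], two distinct words of length $L=\lfloor n^{\alpha/2}\rfloor$ share their $k$-deck for some $k=\exp(\Omega(\sqrt{\log n}))$. Pad both with the same word. Their traces can be coupled to agree unless more than $k$ of the first $L$ bits survive, which has probability at most $(\varepsilon L)^{k+1}\le2^{-k}$. Distinguishing them thus takes $\Omega(2^k)$ traces, which is more than quasipolynomial in $n$.

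## 7 Poisson Repeat Channel

**Definition 7.1.** The channel PRC$_\varepsilon$ replaces each input bit, independently, by a $\mathrm{Poisson}(\varepsilon)$ number of copies of itself.

**Theorem 7.2.** *For every $\varepsilon\in(0,1]$, Theorems 1.1 and 1.2 hold for $t$ independent outputs of the PRC$_\varepsilon$, with $\varepsilon$ in place of $1-p$.*

*Proof.* We use the same code and the same decoder. The proofs in Sections 4 and 5, and that of Proposition 6.1, rely on three properties of the channel:

1. The input bits are replaced by independent, identically distributed numbers of copies of themselves.
2. The mean number of copies satisfies $\varepsilon\le1$.
3. The number $Z$ of symbols produced by $L$ input bits satisfies Lemmas 2.2 and 2.3.

The first two hold by assumption. For the third, $Z$ is Poisson with mean $\varepsilon L$. So Lemma 2.2 applies, $\Pr[Z=0]=e^{-\varepsilon L}$, and $\mathbb E\binom Zs=(\varepsilon L)^s/s!$. ∎

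## 8 Open Questions

We have not determined the constant in front of $\sqrt{\log t}$. Our bounds place it between $1/3$ and $2$. Our threshold $t_0$ is also large, and good bounds for small $t$, such as $t=2$, seem to need other methods.

Theorem 1.4 places the deck length needed for a random word between $(1-o(1))\log n$ and $(4+o(1))\log n$. A Hankel matrix of rank $n+1$ needs subsequences of length about $2\log n$, so our method cannot reach the lower end. Is the counting bound tight?

Finally, what is the number of traces needed for a random word when $1-p$ tends to zero more slowly than every power of $n$?
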